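\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath}
\usepackage[a4paper,margin=25mm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\Qpb}{\overline{\mathbb Q}_p}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\cD}{\mathcal D}
\newcommand{\cU}{\mathcal U}
\newcommand{\cY}{\mathcal Y}
\newcommand{\sG}{\mathsf G}
\newcommand{\sH}{\mathsf H}
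\newcommand{\one}{\mathbf 1}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\Shb}{\overline{\mathrm{Sh}}}
\newcommand{\Igs}{\mathrm{Igs}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Hk}{\mathrm{Hk}}
\DeclareMathOperator{\Spd}{Spd}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Aut}{Aut}

\title[Shimura varieties with moving legs and the plectic conjecture]{Shimura varieties with moving legs and applications to the plectic conjecture of Nekov\'a\v r--Scholl at $\ell=p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the $p$-torsion cohomology of a compact Shimura variety of abelian type stays locally constant when the legs of its Hodge--Tate modification move independently on the Fargues--Fontaine curve. The proof combines the Igusa stacks of Daniels--van Hoften--Kim--Zhang with Mann's $p$-adic six functors. It follows that the local plectic Galois group at $p$ acts on the mod $p^m$, $p$-adic and completed cohomology, for every $p$ and every level at $p$. When $p$ splits completely in the totally real field, the action lifts to the cohomology complex. This proves the local form of the conjecture of Nekov\'a\v r and Scholl for these varieties with $\ell=p$.
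\end{abstract}

\maketitle

\section{Introduction}

When the group of a Shimura variety is a restriction of scalars from a totally real field $F$, its cohomology tends to behave like that of a product, with one factor for each embedding of $F$. Nekov\'a\v r and Scholl conjectured that the reason is the action of a \emph{plectic} group, much larger than the Galois group. The known local cases of their conjecture concern $\ell$-adic cohomology at a prime $p\neq\ell$. In this article we treat the case $\ell=p$, which is the one relevant to $p$-adic Hodge theory and to completed cohomology.

\subsection{Statement of the main results}\label{sec:main}

Let $F$ be a totally real field of degree $d$, let $\sH$ be a connected reductive group over $F$, and let $(\sG,\mathsf X)$ be a Shimura datum of abelian type with $\sG=\Res_{F/\Q}\sH$. The following hypothesis is in force throughout.

\begin{assumption}\label{ass}
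The Shimura varieties of $(\sG,\mathsf X)$ are compact, and the centre $\mathsf Z$ of $\sG$ is such that $\mathsf Z(\Q)$ is discrete in $\mathsf Z(\A_f)$.
\end{assumption}

For instance, $\sH$ can be the projective unit group of a quaternion division algebra, or a unitary or special orthogonal group that is definite at some real place.

Fix a prime $p$ and an embedding $\overline\Q\hookrightarrow\Qpb$, and write $\Gamma_L=\Gal(\Qpb/L)$. Let $E$ be the completion of the reflex field. We consider levels $K=K^pK_p$ with $K^p$ neat and $K_p$ arbitrary. We denote by $\Sh_K$ the Shimura variety over $E$, and by $\Shb_K$ its base change to $\Qpb$. A finite $\Z_p$-module $M$ with a continuous action of $K_p$ defines a local system $\cM$ on $\Sh_K$. Likewise, a continuous finite-dimensional $\Q_p$-representation $V$ of $K_p$ defines a local system $\cV$.

Put $I=\Hom(F,\Qpb)$. The Hodge cocharacter is a tuple $\mu=(\mu_i)_{i\in I}$, where $\mu_i$ is a conjugacy class of minuscule cocharacters of $\sH\otimes_{F,i}\Qpb$. Let $E_i/\Q_p$ be the field of definition of the pair $(i,\mu_i)$, and let $n_i$ be the dimension of the flag variety of $\mu_i$. Thus $\dim\Sh_K=\sum_i n_i$. The \emph{local plectic group} is
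\[
\Pi=\Aut_{F\otimes\Q_p}(F\otimes_\Q\Qpb)=\{(\gamma_i)\in\Gamma_{\Q_p}^I\colon i\mapsto\gamma_i\circ i\text{ is a permutation of }I\},
\]
and it contains $\Gamma_{\Q_p}$ diagonally. We are interested in the subgroups
\[
\Pi_\mu=\{(\gamma_i)\in\Pi\colon\gamma_i(\mu_i)=\mu_{\gamma_i\circ i}\text{ for all }i\},\qquad \Pi_\mu^\circ=\prod_{i\in I}\Gamma_{E_i}.
\]
The first meets the diagonal in $\Gamma_E$. The second is the kernel of the action of $\Pi_\mu$ on $I$.

By the theory of Igusa stacks, $\Sh_K$ parametrizes modifications of bundles on the Fargues--Fontaine curve of $F\otimes\Q_p$ at $d$ conjugate points, called legs. After ordering $I$, one can let these points move independently. This gives a family $\pi\colon Y_K\to B$ over a product $B$ of $d$ spaces of divisors, whose restriction to the diagonal is $\Sh_K$; see \S\ref{sec:global}. Our first result is geometric.

\begin{theorem}[Theorem \ref{thm:lc}]\label{A}
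For every finite $M$ as above and every $q$, the sheaf $R^q\pi_*\cM$ on $B$ is locally constant with finite stalks.
\end{theorem}

The idea of moving the legs in order to obtain plectic symmetries is due to Li-Huerta \cite{LH1,LH2}, and it was combined with Igusa stacks in \cite{DHKZ2}. For coefficients prime to $p$, local constancy is built into the Hecke operators of Fargues--Scholze \cite{FS}. That theory excludes $p$-torsion coefficients, for which even the cohomology of a disc depends on the base field. Moreover, a general fibre of $\pi$ involves several different untilts and is not given as a rigid analytic variety, so Scholze's finiteness theorem \cite{Sch} does not apply to it. We link every fibre to $\Sh_K$ by a correspondence that is smooth on both sides in the sense of Mann \cite{Mann}, and deduce finiteness from duality. The transfer of smoothness parallels the proof that Igusa stacks are $\ell$-cohomologically smooth for $\ell\ne p$ \cite{DHKZ1,DHKZ2}. The use of duality follows Hansen--Mann \cite{HM}.

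The second result is the plectic action.

\begin{theorem}[Theorem \ref{thm:plectic}]\label{B}
Let $M$ be finite and killed by $p^m$.
\begin{enumerate}
\item The action of $\Gamma_E$ on $H^q(\Shb_K,\cM)$ extends canonically to a continuous action of $\Pi_\mu$. It is functorial in $M$ and compatible with Hecke correspondences and cup products.
\item There is an object of $D^b(\Pi_\mu^\circ,\Z/p^m)$ that has these cohomology groups and whose restriction to $\Gamma_E\cap\Pi_\mu^\circ$ is $R\Gamma(\Shb_K,\cM)$. It is functorial in $M$ and compatible with Hecke correspondences. The only choice made in its construction is an ordering of the embeddings $i$ above each place $v\mid p$ of $F$.
\end{enumerate}
\end{theorem}

For $\ell\neq p$, Li-Huerta constructed the local plectic action on the cohomology of the basic locus \cite{LH2}. Daniels, van Hoften, Kim and Zhang constructed it on the whole cohomology complex when $p$ splits completely in $F$ \cite[\S1.4]{DHKZ2}, and they report that Feng, Tamiozzo and Zhang are studying the remaining primes. For $\ell=p$, the closest work we know is that of Jiang and Pan \cite{JP}. They use partial Sen operators to construct an action of a plectic Lie algebra on the locally analytic completed cohomology of Hilbert modular varieties. Those varieties are not compact and are not covered here. On the other hand, Theorem \ref{B} provides the whole group, applies to torsion classes, and is not restricted to forms of $\mathrm{GL}_2$.

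The third result shows that the $i$-th factor of $\Pi_\mu^\circ$ has the weights of a variety of dimension $n_i$. We write $G_v$ for the factor of $\sG_{\Q_p}$ at a place $v\mid p$, and we give the cyclotomic character Sen weight $1$.

\begin{theorem}[Theorem \ref{thm:sen}]\label{C}
Let $i\in I$ lie above $v$, and suppose that $V$ is trivial on $K_p\cap G_v(\Q_p)$. Then the Sen weights of the factor $\Gamma_{E_i}$ acting on $H^q(\Shb_K,\cV)$ belong to $\{0,-1,\dots,-n_i\}$.
\end{theorem}

No condition is imposed on $V$ at the other places above $p$. In particular, $V$ need not be algebraic, and the weights of $\Gamma_E$ itself need not be integers.

\begin{remark}
If $p$ splits completely in $F$, any representation of $\Gamma_E$ with $E=E_i$ extends to $\Pi_\mu$ through the $i$-th projection, so mere existence would be a weak statement. Theorem \ref{C} excludes such degenerate extensions. Indeed, the Sen operator of the diagonal action is the sum of the commuting Sen operators of the factors. On the top cohomology with coefficients in $\Q_p$ this sum has the single eigenvalue $-\sum_i n_i$. Hence the $i$-th factor acts there with weight exactly $-n_i$, for every $i$.
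\end{remark}

\subsection{The conjecture of Nekov\'a\v r and Scholl}

The global conjecture is \cite[Conjecture 6.1]{NS}. Restricting it to a decomposition group gives the following statement, considered in \cite{LH2} and \cite[\S1.4]{DHKZ2}.

\begin{conjecture}[Nekov\'a\v r--Scholl, local form]\label{conj}
For every prime $\ell$, the complex of $\Gamma_E$-modules $R\Gamma(\Shb_K,\Z_\ell)$ lifts canonically to a complex of $\Pi_\mu$-modules, compatibly with the Hecke action.
\end{conjecture}

\subsection{Applications to the conjecture of Nekov\'a\v r and Scholl}

We first obtain the analogue for $\ell=p$ of the theorem of \cite{DHKZ2}.

\begin{proposition}
If $p$ splits completely in $F$, then Conjecture \ref{conj} holds for $\ell=p$.
\end{proposition}
\begin{proof}
Every $i\in I$ is fixed by $\Gamma_{\Q_p}$, so $\Pi_\mu=\Pi_\mu^\circ$. There is one embedding above each $v$, so Theorem \ref{B}(2) involves no choice. The lift is defined by derived direct images, so it can be applied to the inverse system $(\Z/p^m)_m$. The resulting inverse system of complexes lifts $R\Gamma(\Shb_K,\Z_p)$.
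\end{proof}

At an arbitrary prime, ramified or not, we obtain the conjectured action on all cohomology groups.

\begin{proposition}\label{prop:completed}
The action of $\Gamma_E$ on each of the groups
\[
H^q(\Shb_K,\Z_p),\qquad H^q(\Shb_K,\cV),\qquad \widetilde H^q(K^p)=\varprojlim_m\varinjlim_{K_p}H^q(\Shb_{K^pK_p},\Z/p^m)
\]
extends canonically to a continuous action of $\Pi_\mu$ commuting with the Hecke operators. On $\widetilde H^q(K^p)$ it commutes with $\sG(\Q_p)$.
\end{proposition}
\begin{proof}
By Theorem \ref{B}(1), the transition maps in $m$ and $K_p$, and the translations by $\sG(\Q_p)$, are equivariant. For $\cV$, use the quotients of a $K_p$-stable lattice. Functoriality shows that the result does not depend on the lattice.
\end{proof}

\begin{remark}
When $p$ is not totally split, we lift the \emph{integral complex} only to the finite index subgroup $\Pi_\mu^\circ$. This part of Conjecture \ref{conj} remains open, as does the non-compact case. With coefficients in $\Q_p$ there is no such restriction. Indeed, the hard Lefschetz theorem for the canonical bundle splits $R\Gamma(\Shb_K,\Q_p)$ canonically into the sum of its cohomology groups \cite{Del}, and Proposition \ref{prop:completed} applies to these.
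\end{remark}

Section \ref{sec:prelim} collects the results that we quote on bundles, Igusa stacks and six functors. Section \ref{sec:local} is local, and studies chains of modifications. In Section \ref{sec:global} we construct $Y_K$ and prove Theorem \ref{A}. Theorems \ref{B} and \ref{C} are proved in Section \ref{sec:actions}. Appendix \ref{app} contains the form of Drinfeld's lemma with $p$-torsion coefficients that we need.

\section{Preliminaries}\label{sec:prelim}

We use the language of diamonds and v-stacks of \cite{ECD}. Let $C$ be the completion of $\Qpb$, let $k=\overline\F_p$, and let $\varphi$ denote the absolute Frobenius of any v-stack over $\F_p$. Unless otherwise stated, $R\Gamma$ and $Rf_*$ refer to the v-topology, so that $Rf_*$ commutes with every base change. A \emph{finite local system} is a locally constant sheaf of finite abelian $p$-groups. Its v-cohomology agrees with its \'etale cohomology \cite[\S14]{ECD}. Kernels, cokernels and extensions of finite local systems are again finite local systems.

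By a \emph{test space} we mean a strictly totally disconnected perfectoid space. Test spaces form a basis of the v-topology. On a test space, torsors under $p$-adic Lie groups are trivial, untilts over $\Q_p$ exist, and every such untilt can be given the structure of a space over $C$.

\subsection{Bundles and modifications}\label{sec:bundles}

Write $G=\sG_{\Q_p}=\prod_{v\mid p}G_v$, where $G_v=\Res_{F_v/\Q_p}H_v$. Let $X_S$ be the Fargues--Fontaine curve over $\Q_p$ of a perfectoid space $S$. Then
\[
X_{S,F}=X_S\otimes_\Q F=\bigsqcup_{v\mid p}X_{S,v},
\]
where $X_{S,v}$ is the curve attached to $F_v$. A $G$-bundle on $X_S$ is the same as an $\sH$-bundle on $X_{S,F}$. Let $\Bun_G$ be the stack of these bundles. The geometrically trivial ones form an open substack $[*/G(\Q_p)]$, and the Kottwitz invariant is locally constant on $\Bun_G$ \cite[Theorems III.2.4 and III.2.7]{FS}.

We normalize types so that the modification of type $t\mapsto t^a$ of a line bundle $\mathcal L$ at $x$ is $\mathcal L(ax)$. The target of the Hodge--Tate period map is the space $\Gr_\lambda\to\Spd E$ of modifications of type $\lambda$ of the trivial $G$-bundle. Here $\lambda=(\lambda_i)$ is $\mu$ or $\mu^{-1}$ according to conventions, and the sign will play no role.

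We shall use two facts. First, let $S^\sharp\subset X_{S,F}$ be the divisor given by an untilt over $E_i$. The modifications of type $\lambda_i^{\pm1}$ of a bundle $\cE$ along it are parametrized by the diamond of a flag bundle over $S^\sharp$. This flag bundle is associated with the torsor $\cE|_{S^\sharp}$, and it is smooth and projective of relative dimension $n_i$. This is the Bia{\l}ynicki-Birula isomorphism \cite[Proposition 19.4.2]{SW}, and it holds equally for $G$ and $\lambda$.

Second, the image of $\Gr_\lambda\to\Bun_G$ is an open substack $\Bun_{G,\lambda}$. Over a geometric point with any given untilt, a bundle is a modification of type $\lambda$ of the trivial one if and only if two conditions hold: its Kottwitz invariant takes the value determined by $\lambda$, and its Harder--Narasimhan vectors satisfy
\begin{equation}\label{eq:HN}
\nu_v\leq\sum_{i\mid v}\bar\lambda_i\qquad\text{for all }v\mid p.
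\end{equation}
Here $\bar\lambda_i$ is the average of the dominant representative of $\lambda_i$ under the Galois group of $F_v$, and classical points of $X_{S,v}$ have degree one. This is \cite[Proposition 3.5.3]{CS} together with \cite[Proposition A.9]{Rap}, rewritten by Shapiro's lemma.

\begin{lemma}\label{lem:lift}
Every map from a test space $T$ to $\Bun_{G,\lambda}\times\Spd E$ lifts to $\Gr_\lambda$.
\end{lemma}
\begin{proof}
Consider the flag bundle over $T^\sharp$ of modifications of type $\lambda^{-1}$ of the given bundle. The locus where the modified bundle is geometrically trivial is open, and it meets every geometric fibre. It therefore has sections locally on $T$, hence a global section. The $G(\Q_p)$-torsor of trivializations of the corresponding bundle is trivial.
\end{proof}

\subsection{Igusa stacks}

Let $\Sh_\infty^\diamond=\varprojlim_K\Sh_K^\diamond$. By Assumption \ref{ass}, it is a $K$-torsor over $\Sh_K^\diamond$. The following theorem is proved in \cite[\S1.2]{DHKZ2}, following \cite{Zha,DHKZ1,Kim}. The compatibilities in it are those of \cite[Definition 5.4]{Kim}.

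\begin{theorem}[Daniels--van Hoften--Kim--Zhang]\label{thm:igusa}
There is a small v-stack $\Igs$ over $\F_p$ with an action of $\sG(\A_f^p)$, an invariant map $\Igs\to\Bun_{G,\lambda}$, and a $\sG(\A_f)$-equivariant isomorphism over $\Spd E$
\[
\Sh_\infty^\diamond\simeq\Igs\times_{\Bun_G}\Gr_\lambda .
\]
Under it, the absolute Frobenius of $\Sh^\diamond_\infty$ corresponds to $\mathrm{id}\times\varphi$.
\end{theorem}

The map $\mathrm{id}\times\varphi$ makes sense because the Frobenius of $S$ induces the identity of $X_S$. We put $\Igs_{K^p}=[\Igs/K^p]$.

\subsection{The $p$-adic six functors}

For a small v-stack $X$ over $\Spd C$, let $\cO^{\sharp+}\subset\cO^\sharp$ be the structure sheaves of the corresponding untilt. Let $\cD(X)$ be Mann's category of $\varphi$-modules in solid almost $\cO^{\sharp+}/p$-modules on $X$, and let $\one$ be its unit object. Symbols such as $f_*$ and $f_!$, without the letter $R$, refer to these categories. A map is called \emph{bdcs} if it is $p$-bounded, locally compactifiable and representable in locally spatial diamonds. The larger class of \emph{$p$-fine} maps is defined in \cite[\S2]{HM}. We need the following properties.

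\begin{enumerate}
\item[(M1)] The categories $\cD(X)$ satisfy v-descent and carry six functors. The functors $f_!$ and $f^!$ are defined for $p$-fine maps, a class stable under composition and base change. Base change and the projection formula hold for $f_!$ (\cite[\S\S3.6, 3.9]{Mann}, \cite[\S2]{HM}).

\item[(M2)] The class of bdcs maps is stable under composition and base change. It contains the maps of rigid analytic varieties, the separated \'etale maps and the proper quasi-pro-\'etale maps. A map is proper and bdcs if its base changes to all test spaces are, and then $f_!=f_*$ (\cite[\S\S3.5, 3.6]{Mann}, \cite[Proposition 13.4]{ECD}).

\item[(M3)] For a bdcs map of small v-stacks, \emph{$p$-cohomological smoothness} is stable under composition and base change, and is v-local on the target. It holds for \'etale maps and for smooth maps of analytic adic spaces over $\Q_p$. It is a property of the underlying map, independent of the untilt used for the coefficients. If $f$ has it, then $f^!\one$ is invertible and the natural map $f^!\one\otimes f^*(-)\to f^!(-)$ is an isomorphism (\cite[\S\S3.8, 3.10]{Mann}).

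\item[(M4)] If a profinite group $K_p$ has finite $p$-cohomological dimension and acts trivially on $X$, then $f\colon[X/K_p]\to X$ is $p$-fine and $f_!=f_*$ (\cite[\S\S1.3, 3]{HM}).

\item[(M5)] The functor $A\mapsto A\otimes\cO^{\sharp+}/p$, from overconvergent complexes of \'etale $\F_p$-sheaves on $X$ to $\cD(X)$, is fully faithful and commutes with pullback. It identifies the perfect complexes with the dualizable objects (\cite[Theorem 3.9.23]{Mann}).
\end{enumerate}

\section{Local spaces of modifications}\label{sec:local}

\subsection{Legs}

For a finite extension $L/\Q_p$, or for $L=C$, put
\[
D_L=(\Spd L/\varphi^\Z)\times\Spd k.
\]
Thus $D_{\Q_p}$ is the space $\mathrm{Div}^1$ of \cite{FS}, and $D_C\to D_L$ is a $\Gamma_L$-torsor. From now on all spaces are taken over $k$, unless we indicate otherwise. The base of our families is
\[
B=\prod_{i\in I}D_{E_i}.
\]
An $S$-point of $D_{E_i}$ is locally an untilt of $S$ over $E_i$. By means of $i$, it defines a divisor $x_i$ of degree one on $X_{S,F}$, along which modifications of type $\lambda_i$ make sense.

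Let $L/\Q_p$ be a finite Galois extension containing all the $E_i$. Put $B_L=D_L^I$, and let $U_L\subset B_L$ be the open subspace where the divisors $x_i$ are pairwise disjoint. The finite group $\Pi_\mu/\Gamma_L^I$ acts on $B_L$: the element $(\gamma_i)$ applies $\gamma_i$ to the $i$-th coordinate and moves it to position $\gamma_i\circ i$. By the definition of $\Pi_\mu$, this only changes the indexing of the family of divisors $x_i$ with their types. In particular $U_L$ is stable.

The diagonal $\delta\colon D_L\to B_L$ is $\Gamma_E$-equivariant. It lands in $U_L$, because the preimage in $X_{S,F}$ of a divisor $S^\sharp\subset X_S$ defined over $L$ is the disjoint union of the $x_i$.

\subsection{Chains of modifications}

Choose an ordering $i_1,\dots,i_d$ of $I$. Let $\Hk\to B$ be the stack of chains
\[
\cE_0\dashrightarrow\cE_1\dashrightarrow\cdots\dashrightarrow\cE_d
\]
of $\sH$-bundles on $X_{S,F}$, where the $r$-th arrow is a modification of type $\lambda_{i_r}$ at $x_{i_r}$. Let $\Gr\to B$ classify such chains together with a trivialization of $\cE_0$. The group $G(\Q_p)$ acts on $\Gr$, and $\cE_d$ defines an invariant map $\beta\colon\Gr\to\Bun_G$.

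Modifications at disjoint divisors commute. Hence $\Gr$ depends only on the ordering of the embeddings above each $v$. For the same reason, $\Gr\times_BU_L$ classifies bundles $\cE$ with a trivialization outside $\bigcup_ix_i$ that has type $\lambda_i$ at $x_i$. This description does not involve the ordering. It gives an action of $\Pi_\mu/\Gamma_L^I$ on $\Gr\times_BU_L$ that commutes with $G(\Q_p)$ and leaves $\beta$ invariant. On the diagonal it gives a $\Gamma_E$-equivariant isomorphism over $\Bun_G$,
\begin{equation}\label{eq:diagGr}
\Gr\times_BD_L\simeq(\Gr_{\lambda,L}/\varphi^\Z)\times\Spd k.
\end{equation}

\begin{proposition}\label{prop:local}
\begin{enumerate}
\item The map $\Gr\to B$ is proper and bdcs.
\item The map $[\Gr/K_p]\to\Bun_G\times B$ induced by $\beta$ is bdcs and $p$-cohomologically smooth.
\item The map $\beta$ factors through $\Bun_{G,\lambda}$.
\end{enumerate}
\end{proposition}
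\begin{proof}
Consider the map that forgets the first or the last bundle of a chain. After base change to a test space $T$, the relevant leg comes from an untilt $T^\sharp$, and the map becomes a flag bundle over $T^\sharp$. By (M2) and (M3) it is proper, bdcs and $p$-cohomologically smooth. Composing $d$ such maps proves (1). It also shows that $\Hk\to\Bun_G\times B$, given by $\cE_d$, is bdcs and $p$-cohomologically smooth. The map $[\Gr/K_p]\to\Hk$ is a base change of
\[
[*/K_p]\longrightarrow[*/G(\Q_p)]\subset\Bun_G,
\]
which is separated and \'etale. This proves (2).

For (3), we check the two conditions of \S\ref{sec:bundles} at each geometric point. The space $\Gr$ is a tower of flag bundles over the connected base $B$, so it is connected. The Kottwitz invariant of $\cE_d$ is therefore constant, and it has the required value on the diagonal by \eqref{eq:diagGr}.

Now fix $v$, and let $\xi$ be a Galois invariant dominant weight of $H_v$. Choose a representation $\rho$ of $H_v$ over $F_v$ that is geometrically a multiple of the irreducible representation of highest weight $\xi$. The largest slope of the vector bundle $\rho(\cE_d)$ on $X_{S,v}$ is $\langle\xi,\nu_v\rangle$. If $i=i_r$ lies above $v$, then
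\[
\rho(\cE_r)\subseteq\rho(\cE_{r-1})\bigl(\langle\xi,\bar\lambda_i\rangle\,x_i\bigr),
\]
so the $r$-th step raises the largest slope by at most $\langle\xi,\bar\lambda_i\rangle$. The other steps do not affect $X_{S,v}$. As $\cE_0$ is trivial, we obtain $\langle\xi,\nu_v\rangle\leq\sum_{i\mid v}\langle\xi,\bar\lambda_i\rangle$. Both sides of \eqref{eq:HN} are Galois invariant, so these inequalities for all $\xi$ imply \eqref{eq:HN}.
\end{proof}

\section{Shimura varieties with moving legs}\label{sec:global}

\subsection{The family}

Define $Y=\Igs\times_{\Bun_G}\Gr$. It carries an action of $\sG(\A_f)$ over $B$. We put
\[
Y_K=[Y/K]=\Igs_{K^p}\times_{\Bun_G}[\Gr/K_p],\qquad\pi\colon Y_K\longrightarrow B.
\]
We treat $Y_K$ as a stack, and never need to know that the action of $K$ is free. The module $M$ defines a local system on $[*/K_p]$, whose pullback to $Y_K$ is again denoted by $\cM$.

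The group $\Pi_\mu/\Gamma_L^I$ acts on $Y\times_BU_L$ through the second factor, and it commutes with $\sG(\A_f)$. By \eqref{eq:diagGr} and Theorem \ref{thm:igusa}, including its last sentence, we have isomorphisms
\begin{equation}\label{eq:diag}
Y_K\times_BD_L\simeq(\Sh_{K,L}^\diamond/\varphi^\Z)\times\Spd k.
\end{equation}
They are $\Gamma_E$-equivariant, and compatible with the Hecke action and with $\cM$. They also hold, without the equivariance, for any finite extension $L$ containing the $E_i$.

\begin{lemma}\label{lem:proper}
The map $Y_K\to[B/K_p]$ is proper and bdcs.
\end{lemma}
\begin{proof}
The diamond $\Sh_{K^p}^\diamond=\Sh_\infty^\diamond/K^p$ is a $K_p$-torsor over the projective variety $\Sh_K$. By (M2), it is proper and bdcs over $\Spd E$. The period map $\Sh_{K^p}^\diamond\to\Gr_\lambda$ is the composite of its graph, which is a closed immersion, and a base change of $\Sh^\diamond_{K^p}\to\Spd E$. So it is proper and bdcs as well.

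By Lemma \ref{lem:lift} and Theorem \ref{thm:igusa}, every base change of $\Igs_{K^p}\to\Bun_{G,\lambda}$ to a test space is a base change of the period map. Hence $\Igs_{K^p}\to\Bun_{G,\lambda}$ is proper and bdcs. By Proposition \ref{prop:local}(3), the map $[Y/K^p]\to\Gr$ is a base change of it. Composing with Proposition \ref{prop:local}(1), we see that $[Y/K^p]\to B$ is proper and bdcs. This is the base change of the map in the statement along $B\to[B/K_p]$, and every test space over $[B/K_p]$ lifts to $B$.
\end{proof}

\subsection{Local constancy}

For a map $x\colon S\to B$, write $Y_x=Y_K\times_BS$.

\begin{proposition}\label{prop:dual}
Assume that $K_p$ is torsion-free. Let $S$ be a test space with maps $x\colon S\to B$ and $y\colon S\to\Spd C$, and let $f\colon Y_x\to S$ be the projection. Then $f_*\one\in\cD(S)$ is dualizable, and its formation commutes with base change.
\end{proposition}
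\begin{proof}
The map $f$ factors as $Y_x\to[S/K_p]\to S$. By the theorems of Lazard and Serre, $K_p$ has finite $p$-cohomological dimension. Thus Lemma \ref{lem:proper}, (M2) and (M4) show that $f$ is $p$-fine and that $f_!=f_*$, also after any base change. This proves the last assertion.

The untilt $y$ defines a diagonal point $x'\colon S\to B$. By \eqref{eq:diag}, the space $Y_{x'}$ is the diamond of $\Sh_K\times_ES^\sharp$. In particular $Y_{x'}\to S$ is bdcs and $p$-cohomologically smooth. Form the fibre product
\[
Z=Y_x\times_{\Igs_{K^p}\times S}Y_{x'},\qquad Y_x\xleftarrow{\ g\ }Z\xrightarrow{\ g'\ }Y_{x'}.
\]
Both $g$ and $g'$ are base changes of the map in Proposition \ref{prop:local}(2), so both are bdcs and $p$-cohomologically smooth. Therefore so is $f\circ g$, which is also the composite $Z\to Y_{x'}\to S$. Moreover $g$ is a v-cover, because $Y_{x'}\to\Igs_{K^p}\times S$ is one by Lemma \ref{lem:lift}.

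For $N\in\cD(S)$, consider the natural map
\[
\theta_f\colon f^!\one\otimes f^*N\longrightarrow f^!N.
\]
By (M3) we have $g^!=g^!\one\otimes g^*$, with $g^!\one$ invertible. Hence $g^!\theta_f$ is identified with $\theta_{f\circ g}$, which is an isomorphism. The functor $g^!$ is conservative, since $g^*$ is. It follows that $\theta_f$ is an isomorphism.

Put $P=f_*\one=f_!\one$. By adjunction and the projection formula,
\[
\underline{\Hom}(P,N)=f_*f^!N=f_*(f^!\one\otimes f^*N)=(f_*f^!\one)\otimes N=\underline{\Hom}(P,\one)\otimes N.
\]
So the natural map $\underline{\Hom}(P,\one)\otimes N\to\underline{\Hom}(P,N)$ is an isomorphism for all $N$, which means that $P$ is dualizable.
\end{proof}

\begin{theorem}\label{thm:lc}
Let $K_p$ be arbitrary and let $M$ be finite. Then every $R^q\pi_*\cM$ is a finite local system on $B$. Moreover, for $S$, $x$, $y$ and $f$ as in Proposition \ref{prop:dual}, the natural map
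\begin{equation}\label{eq:prim}
Rf_*\cM\otimes_\Z\cO^{\sharp+}\longrightarrow Rf_*(\cM\otimes_\Z\cO^{\sharp+})
\end{equation}
is an almost isomorphism.
\end{theorem}
\begin{proof}
Both statements can be checked over test spaces $S$. Suppose first that $K_p$ is torsion-free and that $M=\F_p$. By Proposition \ref{prop:dual} and (M5), there is a perfect complex $A$ of $\F_p$-sheaves on $S$ with $f_*\one\simeq A\otimes\cO^{\sharp+}/p$. Let $S'\to S$ be another test space, and let $f'$ be the base change of $f$. Using the full faithfulness in (M5) on $Y_x\times_SS'$ and on $S'$, we find
\[
R\Gamma(Y_x\times_SS',\F_p)=\RHom(\one,\one)=\RHom(\one,f'_*\one)=\RHom(\one,(f_*\one)|_{S'})=R\Gamma(S',A),
\]
functorially in $S'$. Hence $R^qf_*\F_p$ is the cohomology sheaf $\mathcal H^q(A)$, which is a finite local system. The same computation after forgetting the Frobenius gives a compatible almost isomorphism between $R\Gamma(Y_x\times_SS',\cO^{\sharp+}/p)$ and $R\Gamma(S',A\otimes\cO^{\sharp+}/p)$. This proves \eqref{eq:prim}.

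By d\'evissage, both statements follow whenever $K_p$ is torsion-free and acts trivially on $M$. In general, choose an open normal subgroup $K_p'\subset K_p$ with these properties, and let $Q=K_p/K_p'$. The direct images at level $K_p$ are obtained from those at level $K'_p$ by applying $R\Gamma(Q,-)$. This functor is computed by finite products. So it preserves bounded below complexes whose cohomology sheaves are finite local systems, and it commutes with tensoring by the flat sheaf $\cO^{\sharp+}$.
\end{proof}

\section{Plectic actions and their weights}\label{sec:actions}

\subsection{Construction of the action}

Let $\psi$ be the morphism from the v-topos of $B$ to the topos of discrete $\Pi_\mu^\circ$-sets that is defined by the torsor $D_C^I\to B$. Define $\psi_L$ in the same way for $D_L$ and $\Gamma_L$. We put
\[
\mathbf R_K(M)=R\psi_*R\pi_*\cM\in D^+(\Pi_\mu^\circ,\Z/p^m).
\]

\begin{theorem}\label{thm:plectic}
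The restriction of $\mathbf R_K(M)$ to $\Gamma_E\cap\Pi_\mu^\circ$ is canonically isomorphic to $R\Gamma(\Shb_K,\cM)$. The resulting action of $\Pi_\mu^\circ$ on $H^q(\Shb_K,\cM)$ extends to an action of $\Pi_\mu$, which restricts to the usual action of $\Gamma_E$ and is independent of the ordering of $I$. These structures have the compatibilities listed in Theorem \ref{B}.
\end{theorem}
\begin{proof}
By Theorem \ref{thm:lc} and Proposition \ref{prop:drinfeld}, we have $R\pi_*\cM=\psi^*\mathbf R_K(M)$. Let $L$ be a finite extension of $\Q_p$ containing the $E_i$, and let $\pi_L$ be the base change of $\pi$ to the diagonal $D_L$. Then $R\pi_{L*}\cM$ is the pullback under $\psi_L$ of $\mathbf R_K(M)|_{\Gamma_L}$. Applying Proposition \ref{prop:drinfeld} to $D_L$ gives
\[
\mathbf R_K(M)|_{\Gamma_L}=R\psi_{L*}R\pi_{L*}\cM.
\]

By \eqref{eq:diag}, the rule $T\mapsto(T^\diamond/\varphi^\Z)\times\Spd k$, for $T$ \'etale over $\Sh_{K,L}$, defines a morphism from the v-topos of $Y_K\times_BD_L$ to the \'etale topos of $\Sh_{K,L}$. It is compatible with the morphisms of both topoi to discrete $\Gamma_L$-sets. Pullback therefore gives a map in $D^+(\Gamma_L,\Z/p^m)$,
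\begin{equation}\label{eq:comp}
R\Gamma(\Shb_K,\cM)\longrightarrow R\psi_{L*}R\pi_{L*}\cM.
\end{equation}
The $q$-th cohomology of the target is the stalk of $R^q\pi_{L*}\cM$ at $\Spd C\to D_L$, that is, $H^q(\Sh_{K,C}^\diamond,\cM)$. On this group \eqref{eq:comp} is the comparison map from algebraic to analytic \'etale cohomology, which is bijective (\cite[\S3.7]{Hub}, \cite[Lemma 15.6]{ECD}). So \eqref{eq:comp} is an isomorphism, and in particular $\mathbf R_K(M)$ is bounded. Taking for $L$ the compositum of the $E_i$ proves the first assertion.

Fix $q$, and put $\cN=R^q\pi_*\cM$ and $N=H^q(\mathbf R_K(M))$. Choose $L$ Galois over $\Q_p$ and so large that $\Gamma_L^I$ acts trivially on $N$. Then $\cN$ is constant on $B_L$. The spaces $B_L$, $U_L$ and $D_L$ are connected by Lemma \ref{lem:conn}. Hence the restriction maps
\[
N=H^0(B_L,\cN)\longrightarrow H^0(U_L,\cN)\xrightarrow{\ \delta^*\ }H^0(D_L,R^q\pi_{L*}\cM)
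\]
are bijective. The group $\Pi_\mu/\Gamma_L^I$ acts on the family $Y_K\times_BU_L\to U_L$ with its local system $\cM$, and hence on the middle term. This extends the action of $\Pi_\mu^\circ$ on $N$.

The map $\delta^*$ is $\Gamma_E$-equivariant. So is the identification of the last term with $H^q(\Shb_K,\cM)$ given by \eqref{eq:comp}, because \eqref{eq:diag} is equivariant. Thus $\Gamma_E\subset\Pi_\mu$ acts in the usual way. The family over $U_L$, the action on it and the isomorphism \eqref{eq:diag} do not involve the ordering of $I$, and they are compatible with enlarging $L$. So the action on $H^q(\Shb_K,\cM)$ depends on neither choice.

Finally, morphisms of coefficients, cup products, translations by $\sG(\A_f)$, and pullbacks and traces along the finite \'etale maps $Y_{K'}\to Y_K$ are all defined over $B$. Over $U_L$ they commute with $\Pi_\mu$, and on the diagonal they are the usual operations. This gives the remaining assertions.
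\end{proof}

\subsection{A vanishing lemma}

Let $\chi$ be the cyclotomic character. Given $s\in\Qpb$, we take a finite extension $L/\Q_p$ so large that it contains $s$ and $\mu_{2p}$, that $L(\mu_{p^\infty})/L$ is totally ramified, and that $\chi^s=\exp(s\log\chi)$ converges on $\Gamma_L$. We write $L_\infty$ for the completion of $L(\mu_{p^\infty})$. On a v-stack over $\Spd L$, let $\cO^\sharp(-s)$ denote the twist of $\cO^\sharp$ by $\chi^{-s}$.

For an affinoid perfectoid space $T$ of characteristic $p$, let $\cY_T$ be the usual adic space over $L$ with $\cY_T^\diamond=T\times_{\F_p}\Spd L$. It becomes perfectoid after base change to $L_\infty$, and $\cY_T/\varphi_T^\Z=X_T\otimes L$ (see \cite[\S II.1]{FS}).

\begin{lemma}\label{lem:van}
Let $\mathcal X\to\cY_T$ be a smooth morphism of adic spaces of relative dimension $n$. If $s\notin\{0,-1,\dots,-n\}$, then $R\Gamma(\mathcal X^\diamond,\cO^\sharp(-s))=0$.
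\end{lemma}
\begin{proof}
We use the toric computation of \cite[\S\S5, 6]{Sch}. The \'etale site of $\mathcal X$ has a basis of affinoids $\cU$ that are obtained from the $n$-dimensional torus over an affinoid of $\cY_T$ by rational localizations and finite \'etale maps. It is enough to treat such a $\cU$.

Adjoin $\mu_{p^\infty}$ and all $p$-power roots of the coordinates $z_1,\dots,z_n$. This gives an affinoid perfectoid torsor over $\cU$ under $\Z_p(1)^n\rtimes\Gal(L_\infty/L)$, with ring of functions
\[
\widehat{\bigoplus_{a\in(\Z[1/p]\cap[0,1))^n}}\bigl(\cO(\cU)\widehat\otimes_LL_\infty\bigr)z^a.
\]
The cohomology in question is the continuous cohomology of this ring, twisted by $\chi^{-s}$. If $a\neq0$, some standard generator of $\Z_p(1)^n$ acts on the $a$-th summand by a root of unity $\zeta\neq1$, and $\zeta-1$ divides $p$. So these summands contribute nothing. The cohomology of $\Z_p(1)^n$ in degree $r$ is therefore a sum of $\binom nr$ copies of $\cO(\cU)\widehat\otimes_LL_\infty(\chi^{-s-r})$.

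For $0\le r\le n$ the character $\chi^{-s-r}$ has infinite order. By Tate's theorem \cite[\S3]{Tate}, if $\gamma$ generates $\Gal(L_\infty/L)\simeq\Z_p$, then $\gamma-1$ is an automorphism of the Banach space $L_\infty(\chi^{-s-r})$. It remains one after completed tensor product with $\cO(\cU)$, and the lemma follows.
\end{proof}

\subsection{Partial Sen weights}

\begin{theorem}\label{thm:sen}
Let $i\in I$ lie above $v$, and let $V$ be trivial on $K_p\cap G_v(\Q_p)$. The eigenvalues of the Sen operator of $N^q=H^q(\Shb_K,\cV)$, regarded as a representation of the factor $\Gamma_{E_i}\subset\Pi_\mu^\circ$, lie in $\{0,-1,\dots,-n_i\}$.
\end{theorem}
\begin{proof}
Shrinking $K_p$ only enlarges $N^q$. So we may assume that $K_p=K_v\times K^v$ according to the decomposition $G=G_v\times G^v$, where $G^v=\prod_{w\neq v}G_w$. By Theorem \ref{thm:plectic} we may also assume that $i=i_1$. The eigenvalues are algebraic over $\Q_p$. Take $s\in\Qpb$ outside $\{0,\dots,-n_i\}$, and choose $L\supset E_i$ as above.

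We fix all the legs except the first. Choose a geometric point $T_0=\Spa C'\to\prod_{j\neq i}D_C$ and a non-empty affinoid open $\Spa R_0\subset\cY_{T_0}$. Put
\[
S=\Spd R_0\subset T_0\times_{\F_p}\Spd L.
\]
We map $S$ to $B$ by using $\Spd L$ for the $i$-th coordinate and $T_0$ for the others. Let $f\colon Y_S\to S$ be the base change of $\pi$, and let $\cO^\sharp$ be the structure sheaf coming from $\Spd L$.

\emph{Step 1: $R\Gamma(Y_S,\cV\otimes\cO^\sharp(-s))=0$.} Let $W\to T_0$ be the small v-stack classifying the following data:
\begin{itemize}
\item a point of $\Igs_{K^p}$, with associated bundle $\cE_d$;
\item a chain $\cE_1\dashrightarrow\cdots\dashrightarrow\cE_d$ at the fixed legs;
\item a lift to $[*/K^v]$ of the $G^v$-component of $\cE_1$.
\end{itemize}
The first modification does not change the $G^v$-component. Hence there is a map $Y_S\to W$, and $\cV$ is pulled back from $W$. By descent it suffices to prove the vanishing on $Y_S\times_WT$ for each test space $T\to W$, and there $\cV$ is constant.

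The bundle $\cE_1$ on $X_{T,F}$ pulls back to an $\sH$-torsor on the adic space $\cY_T$, by means of the map $\cY_T\to X_T\otimes L\to X_{T,F}$ defined by $i$. At any perfectoid point of $\cY_T^\diamond=T\times_{\F_p}\Spd L$, this torsor is the restriction of $\cE_1$ to the leg $x_i$. Consequently the modifications $\cE_0$ of $\cE_1$ are parametrized by the diamond of the associated flag bundle over $\cY_T$. To pass from it to $Y_S\times_WT$, we restrict to the preimage of $S$ and lift the $G_v$-component of $\cE_0$ to $[*/K_v]$. Both operations are \'etale. By \cite[Lemma 15.6]{ECD}, $Y_S\times_WT$ is thus the diamond of an adic space that is smooth of relative dimension $n_i$ over $\cY_T$. Now Lemma \ref{lem:van} gives the claim.

\emph{Step 2: comparison.} Let $V^\circ\subset V$ be a stable lattice. By Theorems \ref{thm:lc} and \ref{thm:plectic}, applied to the $V^\circ/p^m$, the cohomology sheaves of $Rf_*\cV^\circ$ are attached to the finitely generated $\Z_p$-modules $H^b(\Shb_K,\cV^\circ)$. Both sides of
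\[
Rf_*\cV^\circ\otimes^{\mathbb L}_{\Z_p}\cO^{\sharp+}\longrightarrow Rf_*(\cV^\circ\otimes_{\Z_p}\cO^{\sharp+})
\]
are therefore derived $p$-complete. The map is an almost isomorphism modulo $p$ by \eqref{eq:prim}, so it is an almost isomorphism. Since $f$ is quasicompact and quasiseparated, we may invert $p$. We obtain
\[
R^bf_*(\cV\otimes\cO^\sharp(-s))=\cN^b\otimes\cO^\sharp(-s),
\]
where $\cN^b$ is the pullback from $\Spd L$ of the representation $N^b$ of $\Gamma_L\subset\Gamma_{E_i}$.

\emph{Step 3: conclusion.} The base change of $S$ to $\Spd C$ is an affinoid perfectoid $\Gamma_L$-torsor over $S$, with ring $R_0\widehat\otimes_LC$. So the Leray spectral sequence of $f$ has
\[
E_2^{a,b}=H^a\bigl(\Gamma_L,R_0\widehat\otimes_L(C\otimes_{\Q_p} N^b)(\chi^{-s})\bigr)=R_0\widehat\otimes_LH^a\bigl(\Gamma_L,(C\otimes_{\Q_p} N^b)(\chi^{-s})\bigr).
\]
The second equality holds because the Banach space $R_0$ has an orthonormal basis and the Galois cohomology groups on the right are finite-dimensional. By the theory of Tate and Sen \cite{Tate,Sen}, these groups vanish for $a\geq2$, and the one with $a=0$ is non-zero exactly when $s$ is a Sen weight of $N^b$. The spectral sequence therefore degenerates. Its abutment is zero by Step 1. Hence $E_2^{0,q}=0$, and $s$ is not a Sen weight of $N^q$.
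\end{proof}

\appendix
\section{Drinfeld's lemma with $p$-torsion coefficients}\label{app}

The derived form of Drinfeld's lemma in \cite[\S IV.7]{FS} is stated for coefficients prime to $p$. We deduce the $p$-torsion version from the statement on fundamental groups and an Artin--Schreier computation. Closely related computations appear in \cite{Far,CKZ}, and we claim no novelty for this appendix.

Let $J$ be a non-empty finite set and let $L_j/\Q_p$ be finite extensions, for $j\in J$. Put
\[
B'=\prod_{j\in J}D_{L_j},\qquad\widetilde B=D_C^J,\qquad\Delta=\prod_{j\in J}\Gamma_{L_j}.
\]
Drinfeld's lemma says that the $\Delta$-torsor $\widetilde B\to B'$ identifies the finite \'etale covers of $B'$ with the finite $\Delta$-sets. See \cite[Theorem 16.3.1]{SW}; over $k$, apply \cite[Proposition IV.7.3]{FS} to the sheaf of $\F_\ell$-algebras of a cover, with $\ell\neq p$. In particular $B'$ is connected.

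\begin{lemma}\label{lem:acyclic}
For every profinite set $P$ and every finite abelian $p$-group $N$, the complex $R\Gamma(\widetilde B\times P,N)$ is the group $\mathcal C(P,N)$ of continuous functions, placed in degree $0$.
\end{lemma}
\begin{proof}
We may take $N=\F_p$. In this proof products are taken over $\F_p$, and we write $D=\Spd C/\varphi^\Z$. We first show that
\begin{equation}\label{eq:acyclic}
R\Gamma(T,\F_p)\xrightarrow{\ \simeq\ }R\Gamma(T\times D,\F_p)
\end{equation}
for every small v-stack $T$. By descent we may assume that $T=\Spa(R,R^+)$ is affinoid perfectoid. A pseudo-uniformizer makes $R$ a Banach algebra over $\Bbbk=\F_p(\!(t)\!)$. Then $T\times D$ is the perfectoid space $T\times_\Bbbk X$, where $X$ is the Fargues--Fontaine curve of $C^\flat$ for the local field $\Bbbk$.

We have $R\Gamma(X,\cO)=\Bbbk$ for the analytic topology \cite[Proposition II.2.5]{FS}, and this is computed by a finite \v Cech complex of Banach spaces. As $R$ has an orthonormal basis over $\Bbbk$, it follows that $R\Gamma(T\times D,\cO)=R$. On perfectoid spaces, the analytic cohomology and the v-cohomology of $\cO$ agree \cite[Proposition 8.8]{ECD}. The Artin--Schreier sequence now gives \eqref{eq:acyclic}.

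Applying \eqref{eq:acyclic} repeatedly, we reduce to the case $\#J=1$. We have $\Spd C\times\Spd k\times P=\Spd C\times\widehat\Z\times P$, whose cohomology is $\mathcal C(\widehat\Z\times P,\F_p)$ in degree $0$. The Frobenius of the first factor acts on it through translation by a generator of $\widehat\Z$. The invariants are $\mathcal C(P,\F_p)$. The coinvariants vanish, because a function of period $r$ has sum zero over a period of length $pr$.
\end{proof}

\begin{proposition}\label{prop:drinfeld}
Let $\psi$ be the morphism from the v-topos of $B'$ to the topos of discrete $\Delta$-sets. The functors $\psi^*$ and $R\psi_*$ are inverse equivalences between bounded below complexes of discrete $(\Z/p^m)[\Delta]$-modules with finite cohomology groups, and bounded below complexes of $\Z/p^m$-sheaves on $B'$ whose cohomology sheaves are finite local systems.
\end{proposition}
\begin{proof}
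By Drinfeld's lemma, every finite local system has the form $\psi^*N$ for a finite $\Delta$-module $N$. Let $\Delta'\subset\Delta$ be open. The \v Cech nerve of $\widetilde B\to\widetilde B/\Delta'$ has terms $\widetilde B\times(\Delta')^a$. So Lemma \ref{lem:acyclic} gives $H^a(\widetilde B/\Delta',\psi^*N)=H^a(\Delta',N)$. Passing to the limit over $\Delta'$, we obtain $R\psi_*\psi^*N=N$. The assertion for complexes follows from the hypercohomology spectral sequence.
\end{proof}

\begin{lemma}\label{lem:conn}
The spaces $D_L$, $B_L$ and $U_L$ of \S\ref{sec:local} are connected.
\end{lemma}
\begin{proof}
For $J\subset I$, let $U_J\subset D_L^J$ be the locus where the $x_j$ with $j\in J$ are pairwise disjoint. The spaces $D_L^J$ are connected by Drinfeld's lemma. We show that $U_J$ is connected by induction on $\#J$, the case $\#J=1$ being known.

The projection $U_{J\cup\{j\}}\to U_J$ is open, because $D_L\to\Spd k$ is $\ell$-cohomologically smooth \cite[Proposition II.1.21]{FS}. As a topological space, its fibre over a geometric point $\Spa C'$ is the complement of finitely many classical points in the curve $X_{C'}\otimes L$. This complement is non-empty and connected. Indeed, by the Lubin--Tate uniformization \cite[\S II.1]{FS}, it is a continuous image of the complement of a set of classical points in a punctured open disc over $C'$.

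Every point has a generalization of rank one. So a locally constant function on $U_{J\cup\{j\}}$ descends to a function on $U_J$. Its level sets are open, hence it is constant.
\end{proof}

\begin{thebibliography}{DHKZ26}

\bibitem[CS17]{CS} A.~Caraiani and P.~Scholze, \emph{On the generic part of the cohomology of compact unitary Shimura varieties}, Ann. of Math. \textbf{186} (2017).

\bibitem[CKZ21]{CKZ} A.~Carter, K.~S.~Kedlaya and G.~Z\'abr\'adi, \emph{Drinfeld's lemma for perfectoid spaces and overconvergence of multivariate $(\varphi,\Gamma)$-modules}, Doc. Math. \textbf{26} (2021).

\bibitem[DHKZ24]{DHKZ1} P.~Daniels, P.~van Hoften, D.~Kim and M.~Zhang, \emph{Igusa stacks and the cohomology of Shimura varieties}, arXiv:2408.01348.

\bibitem[DHKZ26]{DHKZ2} P.~Daniels, P.~van Hoften, D.~Kim and M.~Zhang, \emph{Igusa stacks and the cohomology of Shimura varieties II}, arXiv:2603.24921.

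\bibitem[Del94]{Del} P.~Deligne, \emph{D\'ecompositions dans la cat\'egorie d\'eriv\'ee}, Motives, Proc. Sympos. Pure Math. \textbf{55}, Part 1, 1994.

\bibitem[Far20]{Far} L.~Fargues, \emph{$G$-torseurs en th\'eorie de Hodge $p$-adique}, Compos. Math. \textbf{156} (2020).

\bibitem[FS21]{FS} L.~Fargues and P.~Scholze, \emph{Geometrization of the local Langlands correspondence}, arXiv:2102.13459.

\bibitem[HM22]{HM} D.~Hansen and L.~Mann, \emph{$p$-adic sheaves on classifying stacks, and the $p$-adic Jacquet--Langlands correspondence}, arXiv:2207.04073.

\bibitem[Hub96]{Hub} R.~Huber, \emph{\'Etale cohomology of rigid analytic varieties and adic spaces}, Vieweg, 1996.

\bibitem[JP26]{JP} Y.~Jiang and L.~Pan, \emph{Plectic Lie algebra action on Hilbert modular varieties}, arXiv:2609.34465.

\bibitem[Kim25]{Kim} D.~Kim, \emph{Uniqueness and functoriality of Igusa stacks}, arXiv:2504.15542.

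\bibitem[LH21]{LH1} S.~D.~Li-Huerta, \emph{The plectic conjecture over function fields}, arXiv:2106.05382.

\bibitem[LH22]{LH2} S.~D.~Li-Huerta, \emph{The plectic conjecture over local fields}, arXiv:2208.09962.

\bibitem[Man22]{Mann} L.~Mann, \emph{A $p$-adic 6-functor formalism in rigid-analytic geometry}, arXiv:2206.02022.

\bibitem[NS16]{NS} J.~Nekov\'a\v r and A.~J.~Scholl, \emph{Introduction to plectic cohomology}, Contemp. Math. \textbf{664}, 2016.

\bibitem[Rap18]{Rap} M.~Rapoport, \emph{Accessible and weakly accessible period domains}, appendix to P.~Scholze, \emph{On the $p$-adic cohomology of the Lubin--Tate tower}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{51} (2018).

\bibitem[Sch13]{Sch} P.~Scholze, \emph{$p$-adic Hodge theory for rigid-analytic varieties}, Forum Math. Pi \textbf{1} (2013).

\bibitem[Sch17]{ECD} P.~Scholze, \emph{\'Etale cohomology of diamonds}, arXiv:1709.07343.

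\bibitem[SW20]{SW} P.~Scholze and J.~Weinstein, \emph{Berkeley lectures on $p$-adic geometry}, Ann. of Math. Stud. \textbf{207}, 2020.

\bibitem[Sen80]{Sen} S.~Sen, \emph{Continuous cohomology and $p$-adic Galois representations}, Invent. Math. \textbf{62} (1980).

\bibitem[Tat67]{Tate} J.~Tate, \emph{$p$-divisible groups}, Proceedings of a Conference on Local Fields, Springer, 1967.

\bibitem[Zha23]{Zha} M.~Zhang, \emph{A PEL-type Igusa stack and the $p$-adic geometry of Shimura varieties}, arXiv:2309.05152.

\end{thebibliography}
\end{document}
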